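# The Hilbert property and potential density for hyperkähler varieties with a Lagrangian fibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a hyperkähler variety over a number field with a rational Lagrangian fibration. We prove that rational points on $X$ are potentially dense, as conjectured by Gong. If $X$ has Picard rank at least $3$, we prove that it has the potential Hilbert property, apart from finitely many possible Néron–Severi lattices in each deformation type. We also show that, after a finite extension, the Mordell–Weil rank jumps on a non-thin set in every Lagrangian fibration. This includes every elliptic K3 surface.

## 1. Introduction

Let $k\subset\mathbb C$ be a number field and $Y$ a geometrically integral $k$-variety. A subset of $Y(k)$ is *thin* if it lies in the union of a proper closed subset and finitely many sets $\varphi_j(W_j(k))$, where $W_j$ is integral and $\varphi_j:W_j\to Y$ is dominant and generically finite of degree at least $2$. The variety has the *Hilbert property* if $Y(k)$ is not thin. A property holds *potentially* if it holds after a finite extension of $k$.

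A *hyperkähler variety* is a smooth projective variety $X$ such that $X_{\mathbb C}$ is simply connected and $H^0(X_{\mathbb C},\Omega^2)$ is spanned by a symplectic form. Write $(\ ,\ )$ for the integral Beauville–Bogomolov–Fujiki pairing, $\mathrm{NS}(X)$ for the geometric Néron–Severi lattice, and $\rho$ for its rank. Put
$$d=|\operatorname{disc}H^2(X_{\mathbb C},\mathbb Z)|,$$
which depends only on the deformation type. Conjectures of Campana and Corvaja–Zannier [CZ] predict that $X$ has the potential Hilbert property.

### Previous results

*Potential density.* Bogomolov and Tschinkel [BT] proved it for elliptic K3 surfaces. Higher-dimensional cases were found by Hassett–Tschinkel [HT] and Amerik–Voisin [AV]. Gong [Go] recently proved it for hyperkähler varieties with two rational Lagrangian fibrations, and for those with one such fibration in the four known deformation families. He conjectures it for all hyperkähler varieties with a rational Lagrangian fibration [Go, Conjecture 1.2].

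*The Hilbert property.* Building on [CZ] and Demeio [De], Gvirtz-Chen and Mezzedimi [GM] proved the potential Hilbert property for K3 surfaces with two genus one fibrations. Z. Huang asked about potential Hilbert properties of hyperkähler varieties with a Lagrangian fibration. The question is recorded in [Go], whose results concern density.

*Rank jumps.* Loughran and Salgado [LS] proved that the rank jumps on a non-thin set for geometrically rational elliptic surfaces with a bisection of arithmetic genus zero. Colliot-Thélène [CT] showed that non-thin rank jumps follow from the Hilbert property of the total space. For K3 surfaces, non-thin rank jumps were known under extra hypotheses, such as a second fibration [PS, GM, GS].

### New results

**Theorem A.** *Let $X$ be a hyperkähler variety over a number field such that $\mathrm{NS}(X)$ contains a nonzero isotropic class. After a finite extension, there is a dominant rational map $Y\dashrightarrow X$ from a hyperkähler variety $Y$ with the Hilbert property. In particular, rational points on $X$ are potentially dense.*

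The hypothesis holds if $X$ has a rational Lagrangian fibration, so this proves Gong's conjecture. By Meyer's theorem it also holds whenever $\rho\ge5$.

**Theorem B.** *Let $X$ be as in Theorem A. Then $X$ itself has the potential Hilbert property in each of the following cases.*

1. *No prime divisor of $X_{\mathbb C}$ is vertical for all rational Lagrangian fibrations.*
2. *$X_{\mathbb C}$ has no prime divisor of negative square.*
3. *$\rho\ge3$ and $|\operatorname{disc}\mathrm{NS}(X)|>(24d\sqrt\rho)^{\rho}$.*

There are only finitely many lattices of bounded rank and discriminant. So, in each deformation type, Huang's question has a positive answer for $\rho\geq 3$ outside a finite list of lattices. For $\rho=2$, case 1 covers every $X$ with two fibrations. For K3 surfaces Theorem B follows from [GM]. In higher dimension it is new even for the known deformation types.

For example, take $X$ of $K3^{[2]}$-type with $\mathrm{NS}(X)=\langle6\rangle\oplus\langle-6m^2\rangle$. This is the lattice of the variety of lines on a very general cubic fourfold of discriminant $18m^2$. Here $d=2$, and case 2 applies by (H3) below.

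**Theorem C.** *Let $\pi:X\to B$ be a Lagrangian fibration of a hyperkähler variety over a number field $k$. Let $A\to U$ be the abelian scheme under which $X$ is a torsor over a dense open $U\subset B$. There is a finite extension $k_0/k$ such that, for every finite $K/k_0$, the set*
$$\{b\in U(K):\ X_b(K)\text{ is Zariski dense in }X_b,\ \ \operatorname{rank}A_b(K)>\operatorname{rank}A(K(B))\}$$
*is not thin in $B_K$. In particular, every elliptic K3 surface over a number field has potentially non-thin rank jumps.*

We do not prove the Hilbert property for every $X$ in Theorem A. For instance, it remains open for an elliptic K3 surface of Picard rank $2$ with a section.

### Method and credits

Our method resembles that of [LS]. There, the fibres of a second fibration are multisections which create new points on the fibres of the first. One escapes a thin set by choosing the multisection after the covers are given, according to their ramification. Where [LS] has a conic bundle, we use further abelian fibrations (§2). This extends the surface arguments of [CZ, De] to all dimensions. The theorem of [CDJLZ] takes the place of Faltings's theorem, as it does for Kummer varieties in [GH].

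It remains to find enough fibrations. In §4 we find them on $X$, using a variant of Nikulin's method of narrow parts of polyhedra [Ni]. In §5 we find them on a Shafarevich–Tate twist dominating $X$. The use of such a twist is due to Gong [Go]. Our construction works in every deformation type and also rules out common vertical divisors, which is what the Hilbert property requires.

We rely on the recent proof of the hyperkähler SYZ conjecture in the preprint of Engel–Mauri [EM], obtained independently in [OA]. For the known deformation types that statement was available earlier. We also rely on the theory of twists in [Ab, SV].

## 2. Varieties with several abelian fibrations

Let $Y$ be a smooth projective geometrically integral variety over $k$. For $1\le i\le q$, let $Y_i$ be a smooth projective birational model of $Y$. Let $\pi_i:Y_i\to B_i$ be a surjective morphism whose generic fibre is a torsor under an abelian variety. A prime divisor of $Y_i$ is *horizontal* if it dominates $B_i$, and *vertical* otherwise.

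**Theorem 2.1.** *Assume:*

$(*)$ *every nontrivial finite extension of $\bar k(Y)$ is ramified along a horizontal prime divisor of $Y_{i,\bar k}$ for some $i$.*

*Then, after a finite extension of $k$, there is a non-thin set $G\subset Y(k)$ such that, for every $y\in G$ and every $i$, the fibre of $\pi_i$ through $y$ has Zariski dense $k$-points.*

We use the following result.

**Theorem 2.2** ([CDJLZ, Theorem 1.3]). *Let $F$ be an abelian variety over $k$ and $\Omega\subset F(k)$ a Zariski dense subgroup. Let $Z_j\to F$ be finitely many finite surjective ramified morphisms from normal integral varieties. Then some coset of a finite index subgroup of $\Omega$ avoids the images of all the $Z_j(k)$.*

### Set-up

Choose smooth dense opens $U_i\subset B_i$ over which $Y_i$ is a torsor under an abelian scheme $A_i$ and has a finite étale multisection, of degree $\nu_i$. Summing the differences between $y$ and the points of the multisection gives a morphism
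$$s_i:\pi_i^{-1}(U_i)\to A_i,\qquad s_i(y+a)=s_i(y)+\nu_i a. \tag{2.1}$$
Let $V$ be a common dense open of $Y$ and all the $\pi_i^{-1}(U_i)$. Put $V_i=\pi_i(V)$. The maps $V\to V_i$ are smooth and surjective with geometrically irreducible fibres.

Call a subset of $V(\bar k)$ *saturated* if, for each $i$, it is a union of fibres of $V\to V_i$. Since $V\to V_i$ is open, the closure of a union of its fibres is again a union of its fibres.

**Lemma 2.3.** *There is a dense open $V^\circ\subset V$ such that every saturated set meeting $V^\circ$ is Zariski dense.*

*Proof.* Work over $\bar k$. First,
$$\textstyle\bigcap_i\bar k(B_i)=\bar k. \tag{2.2}$$
Indeed, a nonconstant $g$ in the intersection is a unit along every horizontal divisor. For a large prime $\ell$ it is not an $\ell$-th power in $\bar k(Y)$. Adjoining $g^{1/\ell}$ then contradicts $(*)$.

Let $R^0\subset (V\times V)(\bar k)$ be the equivalence relation generated by the fibres of all the $V\to V_i$. Let $R$ be its reduced closure. For each $i$, $R$ is the inverse image of a reduced closed subscheme of $V_i\times V$. Hence the generic fibre of the first projection $R\to V$, a closed subscheme of $V_{\bar k(V)}$, is defined over each $\bar k(B_i)$.

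A closed subscheme has a smallest field of definition (EGA IV, §4.8). By (2.2), this generic fibre is therefore the base change of a closed subscheme $Z\subset V$. As $R$ contains the diagonal, $Z=V$. Thus $R=V\times V$.

The set $R^0$ is the increasing union of the images, under the endpoint maps, of the irreducible varieties
$$V\times_{V_1}V\times_{V_2}\cdots\times_{V_j}V\qquad(j\ge1,\text{ indices modulo }q).$$
The closures of these images are irreducible, so they stabilise. Hence one image contains a dense open $O\subset V\times V$. Every point in the first projection of $O$ has a dense equivalence class. Take for $V^\circ$ a dense open of this projection that is defined over $k$. ∎

### Good points

Fix a prime $\ell$. The equations $\ell^ja=s_i(y)$, for $j\geq0$, define a tower of finite étale covers of $V$. The limit of its geometric fibres is a torsor under the Tate module $T_\ell A_i$, on which $\pi_1^{\text{ét}}(V)$ acts by affine transformations. Let $\Gamma$ be the image of $\pi_1^{\text{ét}}(V)$ in the product of these $q$ affine groups.

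The group $\Gamma$ is a compact $\ell$-adic Lie group, so its Frattini subgroup $\Phi$ is open [Se1, §10.6]. Let $W\to V$ be the connected Galois cover with group $\Gamma/\Phi$.

Call $y\in V(k)$ *good* if the induced map $\operatorname{Gal}(\bar k/k)\to\Gamma$ is surjective. By the defining property of $\Phi$, this is equivalent to surjectivity onto $\Gamma/\Phi$. Let $G$ be the set of good points.

**Lemma 2.4.**

(a) *After a finite extension of $k$, the open $V^\circ$ contains a good point.*

(b) *If $y$ is good, then $s_i(y)$ generates a Zariski dense subgroup of $A_{i,\pi_i(y)}$.*

(c) *If $y$ is good and $V'\subset V$ is a Zariski open neighbourhood of $y$, then $y+\mathbb Z\,m\,s_i(y)\subset G\cap V'$ for some $m\ge1$.*

*Proof.* (a) Choose a finite étale map from a dense open of $V^\circ$ to an open of affine space. Hilbert's irreducibility theorem gives a rational point over which the fibre of $W$ is connected. The fibre of $V^\circ$ over it is a closed point $y$ whose Galois group surjects onto $\Gamma/\Phi$, hence onto $\Gamma$. Replacing $k$ by $k(y)$ therefore leaves $\Gamma$ unchanged and makes $y$ good.

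(b) Use $y$ as base point. Let $F$ be the fibre of $\pi_i$ through $y$, and put $A=A_{i,\pi_i(y)}$. The geometric fundamental group of $F\cap V$ surjects onto that of $F$. By (2.1), it acts on the $i$-th torsor through all translations in $\nu_iT_\ell A$. So $\Gamma$ preserves no proper nonempty affine subspace of the associated affine space over $\mathbb Q_\ell$.

If (b) fails, then $m\,s_i(y)$ lies in a proper abelian $k$-subvariety $A'\subset A$ for some $m\ge1$. The compatible systems of $\ell$-power division points of $m\,s_i(y)$ that lie in $A'$ form a Galois-stable coset of $T_\ell A'$. Multiplication by $m$ identifies the affine $\mathbb Q_\ell$-spaces attached to $s_i(y)$ and $m\,s_i(y)$. We obtain a proper Galois-stable affine subspace, contradicting goodness.

(c) By Chebotarev's theorem there is a nonempty finite set $S$ of finite places whose decomposition groups for $W_y$ together meet every conjugacy class of $\Gamma/\Phi$. For $v\in S$, the isomorphism class of the torsor $W_{y'}$ over $k_v$ is locally constant in $y'\in V(k_v)$. A subgroup of a finite group that meets every conjugacy class is the whole group. So every rational point close enough to $y$ at all $v\in S$ is good and lies in $V'$.

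Each group $A(k_v)$ is profinite. Hence, for suitable $m$, all points of $y+\mathbb Z\,m\,s_i(y)$ are close enough to $y$. ∎

### Proof of Theorem 2.1

Extend $k$ as in Lemma 2.4(a). By (b) and (c), the closure of $G$ in $V$ contains the fibre of $V\to V_i$ through each point of $G$. It is therefore the closure of a union of such fibres, for each $i$. So it is saturated, and $G$ is Zariski dense by Lemma 2.3.

Now fix a thin set. We may discard the covers that are not geometrically integral, since their rational points are not dense. Let $K_j/k(Y)$ be the function fields of the remaining covers. Let $W_{ij}\to Y_i$ be the normalisation of $Y_i$ in $K_j$. Over $V$ this does not depend on $i$, and we denote it by $W_j\to V$. It suffices to find, in any dense open $V'\subset V$, a good point that lifts to no $W_j(k)$.

By $(*)$, there is a least index $i(j)$ such that $W_{i(j),j}$ is ramified along a horizontal divisor. After shrinking $V'$, the following hold for every fibre $F$ of $\pi_i$ that meets $V'$.

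* If $i<i(j)$, then $W_{ij}|_F\to F$ is finite étale.
* If $i=i(j)$, then $W_{ij}|_F$ is geometrically normal, and each of its geometric components is a ramified cover of $F$.

Indeed, over the generic fibre the first statement follows from purity of the branch locus. The second holds there because the generic fibre of $W_{ij}\to B_i$ is normal and integral, so its geometric components are Galois conjugate. Both statements spread out over a dense open of $B_i$.

We construct points $y_q,y_{q-1},\dots,y_0\in G\cap V'$ such that $y_i$ lifts to no $W_j(k)$ with $i(j)>i$. Any point of $G\cap V'$ serves as $y_q$.

Given $y_i$ with $i\geq1$, let $F$ be the fibre of $\pi_i$ through it, regarded as an abelian variety with origin $y_i$. Lemma 2.4 gives a Zariski dense cyclic subgroup $\Omega\subset F(k)$ contained in $G\cap V'$.

Suppose $i(j)>i$, and let $\varphi:Z\to F$ be a connected component of $W_{ij}|_F$ with a rational point. It is étale, so by the Serre–Lang theorem it is an isogeny followed by a translation. Thus $\varphi(Z(k))$ is a coset of a subgroup containing $(\deg\varphi)F(k)$. This coset does not contain the origin $y_i$, so it is disjoint from $(\deg\varphi)F(k)$. After replacing $\Omega$ by a nonzero multiple, no point of $\Omega$ lifts to any $W_j(k)$ with $i(j)>i$.

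Apply Theorem 2.2 to $\Omega$ and the components of the $W_{ij}|_F$ with $i(j)=i$. It gives a point $y_{i-1}\in\Omega$ that lifts to none of these covers either. This completes the induction, and $y_0$ is the required point. ∎

## 3. Hyperkähler preliminaries

Let $X$ be a complex hyperkähler variety of dimension $2n$. A *Lagrangian fibration* is a surjective morphism $\pi:X\to B$ with connected Lagrangian fibres onto a normal projective variety. Its *class* $f$ is the pullback of an ample class. A *rational Lagrangian fibration* is a Lagrangian fibration on a birational hyperkähler model.

We use the following known facts.

**(H1)** The form has signature $(1,\rho-1)$ on $\mathrm{NS}(X)$. Ample classes pair positively with prime divisors, and distinct prime divisors pair non-negatively. Birational maps between hyperkähler varieties are isomorphisms in codimension one and induce Hodge isometries. A compact hyperkähler manifold with a rational $(1,1)$-class of positive square is projective. See [Hu] and [MZ, §2].

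**(H2)** The class $f$ of a Lagrangian fibration is nef and isotropic, and the generic fibre is a torsor under an abelian variety [HM]. A prime divisor $D$ is vertical if and only if $(D,f)=0$. Indeed, for $h$ ample, the Fujiki relation shows that $D\cdot f^n\cdot h^{n-1}$ is a positive multiple of $(D,f)$.

**(H3)** A prime divisor of negative square is called *exceptional*. The reflection in such a divisor preserves $H^2(X,\mathbb Z)$ [Ma1]. If $v$ is the primitive class on its ray, then $2v/(v,v)$ lies in the dual lattice. Hence
$$-2d\le (v,v)<0. \tag{3.1}$$
In particular, the hyperplanes $v^\perp$ are locally finite in the open positive cone $\mathcal C\subset \mathrm{NS}(X)_{\mathbb R}$.

**(H4)** The closed movable cone is
$$P=\{y\in\overline{\mathcal C}:(y,D)\ge0\text{ for all exceptional prime divisors }D\}.$$
There is a rational polyhedral cone $\Pi\subset P$ whose $\operatorname{Bir}(X)$-translates contain all rational points of $P$ [Ma2, §6, Theorem 6.25].

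**(H5)** A nontrivial nef isotropic line bundle on a compact hyperkähler manifold, projective or not, has a power that is the pullback of an ample bundle under a Lagrangian fibration [EM, Theorem 1.2].

**(H6)** An effective divisor with class in $P$ becomes nef on some birational hyperkähler model [MZ, Theorem 1.2].

The next lemma is a standard consequence.

**Lemma 3.1.** *Every nonzero rational isotropic class in $P$ is proportional to the class of a rational Lagrangian fibration. If $\mathrm{NS}(X)$ contains a nonzero isotropic class, then so does $P\cap\mathrm{NS}(X)$.*

*Proof.* Let $L$ be a line bundle on the given ray. A very general small deformation $(X_t,L_t)$ has $\operatorname{Pic}(X_t)_{\mathbb Q}=\mathbb QL_t$. Its Kähler cone is then its positive cone [Hu], so $L_t$ is nef. By (H5), a power of $L_t$ has a nonzero section. By Baire's theorem and semicontinuity, so does a power of $L$. Now apply (H6) and (H5).

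For the second statement, fix an ample class $h$. Choose a nonzero integral isotropic $f\in\overline{\mathcal C}$ minimising $(f,h)$. If $(f,D)<0$ for an exceptional prime divisor $D$, then reflection in $D$ lowers $(f,h)$. Hence $f\in P$. ∎

**Specialisation.** Finitely many complex hyperkähler varieties, fibrations, line bundles and rational maps can be spread out over a variety over $\bar k$. After shrinking this variety, specialisation at a $\bar k$-point gives data of the same kind. It preserves dominance, birationality, ampleness, and given identities between maps or line bundles. Objects already defined over $\bar k$ are unchanged. (Compare [Go, §2.2].) The specialised data are defined over a number field.

**Proposition 3.2.** *Let $Y$ be a hyperkähler variety over $k$. Suppose $Y_{\mathbb C}$ has rational Lagrangian fibrations with classes $f_1,\dots,f_q$, and no prime divisor is orthogonal to all the $f_i$. Then the conclusion of Theorem 2.1 holds for fibrations with these classes. In particular, $Y$ has the potential Hilbert property.*

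*Proof.* We have $\operatorname{Pic}Y_{\bar k}=\operatorname{Pic}Y_{\mathbb C}$. So, after specialising and extending $k$, we may assume the fibrations are defined over $k$ and have the same classes.

Since $Y_{\bar k}$ is smooth and simply connected, every nontrivial finite extension of $\bar k(Y)$ ramifies along some prime divisor. By (H1) this is a divisor on every model $Y_i$. By (H2) it is horizontal for some $i$. Thus $(*)$ holds. ∎

## 4. Proof of Theorem B

**Proposition 4.1.** *Let $X$ be a complex hyperkähler variety with $\rho\ge3$ and a nonzero isotropic class in $\mathrm{NS}(X)$. Suppose a prime divisor $E$ is orthogonal to every rational isotropic class in $P$. Then*
$$|\operatorname{disc}\mathrm{NS}(X)|\le(24d\sqrt\rho)^\rho .$$

*Proof.* A *root* will mean a vector $v=D/\sqrt{-(D,D)}$ with $D$ an exceptional prime divisor. Its *wall* is $v^\perp$. Distinct roots pair non-negatively. If the walls of $v$ and $v'$ meet inside $\mathcal C$, then $|(v,v')|\le1$ by Cauchy–Schwarz.

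We will find roots that span $\mathrm{NS}(X)_{\mathbb R}$ and have all pairings at most $12$ in absolute value. This suffices. Choose a basis among them and rescale it to primitive integral vectors. By (3.1), the Gram matrix has entries at most $24d$ in absolute value. Its determinant is a nonzero multiple of $\operatorname{disc}\mathrm{NS}(X)$, and Hadamard's inequality gives the bound.

*Step 1: there are finitely many $\operatorname{Bir}(X)$-orbits of roots.* Fix an integral ample class $h$. For a root $v$, the vector
$$y_v=h+(h,v)v$$
is a rational point of $P\cap\mathcal C$. It lies on $v^\perp$ and on no other wall. By (H4), each orbit therefore contains a root whose wall cuts out a face of $\Pi$ having a point on no other wall. The face determines that root, and $\Pi$ has finitely many faces.

*Step 2: a vector with finite orbit.* Let $I$ be the span of the rational isotropic classes in $P$. It is $\operatorname{Bir}(X)$-stable, and nonzero by Lemma 3.1.

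If $\dim I=1$, let $x\in P$ be its primitive integral generator. Otherwise $I$ contains a vector of positive square, so $I^\perp$ is negative definite. Then $E\in I^\perp$ is exceptional and has finite orbit, and we let $x$ be its root.

In both cases $x$ has finite orbit, $x\perp I$, and $(x,x)\in\{0,-1\}$. Moreover $(x,v)\ge0$ for every root $v\ne x$.

*Step 3: every $y\in P$ with $(y,x)\neq0$ lies in $\mathcal C$.* Let $p_1,\dots,p_m$ be rational generators of $\Pi$. For $y=\sum a_jp_j$ with $a_j\ge0$, we have
$$(y,y)\ge\sum a_j^2(p_j,p_j).$$
The isotropic $p_j$ are orthogonal to the whole orbit of $x$. So there is a constant $C$ with $(y,x')^2\le C(y,y)$ for all $y\in\Pi$ and all $x'$ in that finite orbit. By (H4) and continuity, $(y,x)^2\le C(y,y)$ on all of $P$. This proves the claim.

*Step 4: a vertex.* The compact convex set $P\cap\{(\,\cdot\,,h)=1\}$ is not contained in $x^\perp$. So it has an extreme point $y_0\notin x^\perp$. By Step 3, $y_0\in\mathcal C$. Near $y_0$, the cone $P$ is cut out by the finitely many walls through $y_0$. Since $y_0$ is extreme, their roots span $y_0^\perp$.

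None of these roots equals $x$. They are not all orthogonal to $x$, because $x$ is not proportional to $y_0$. Together with Steps 1 and 2, this shows that
$$\mu=\max_{v\text{ a root}}(v,x)$$
exists and is positive.

If $(x,x)=-1$ and $\mu\le2$, then $x$ and the roots of the walls through $y_0$ form the required spanning set.

*Step 5: the remaining case.* Now $(x,x)=0$, or $(x,x)=-1$ and $\mu>2$. Choose a root $v_0$ with $(v_0,x)=\mu$, and put $Q=P\cap v_0^\perp$. The plane spanned by $v_0$ and $x$ has signature $(1,1)$, so its orthogonal complement is negative definite. Hence $Q\cap x^\perp=\{0\}$, and Step 3 gives $Q\setminus\{0\}\subset\mathcal C$.

Let $\Sigma$ be the set of roots whose walls meet $Q\setminus\{0\}$. Then $v_0\in\Sigma$ and $x\notin\Sigma$.

We claim that $\Sigma$ spans $\mathrm{NS}(X)_{\mathbb R}$. Suppose $z\ne0$ is orthogonal to $\Sigma$. The cone $Q$ contains a neighbourhood of $y_{v_0}$ in $v_0^\perp$, so it has dimension $\rho-1\ge2$. Choose $y\in Q\setminus\mathbb Rz$. The set
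$$\{t\in\mathbb R: y+tz\in Q\}$$
is nonempty and closed. It is also open: each such point $y+tz$ lies in $\mathcal C$, and every wall through it contains $z$. So $\overline{\mathcal C}$ contains an affine line, which is impossible. This proves the claim.

Finally put $p=v_0+x/\mu$. Then
$$(p,p)=1+(x,x)/\mu^2\ge 3/4,\qquad |(v,p)|\le2\quad\text{for }v\in\Sigma.$$
Write $v=\lambda_vp+n_v$, with $n_v$ in the negative definite space $p^\perp$. Then $\lambda_v^2(p,p)\le16/3$ and $-(n_v,n_v)\le19/3$. By Cauchy–Schwarz, $|(v,v')|\le35/3<12$ for all $v,v'\in\Sigma$. ∎

**Proof of Theorem B.** In case 1, choose finitely many fibrations whose classes span the same space as the classes of all rational Lagrangian fibrations. Then apply (H2) and Proposition 3.2.

In case 2, $P=\overline{\mathcal C}$. Take a nonzero integral isotropic $f\in P$ and an integral ample class $h$. The class $e=2(f,h)h-(h,h)f$ is isotropic and lies in $P$. By Lemma 3.1, both $e$ and $f$ come from fibrations. Their span contains $h$, so no prime divisor is orthogonal to both. Thus case 1 applies.

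In case 3, Proposition 4.1 and Lemma 3.1 show that case 1 applies. ∎

## 5. A twist with two fibrations

**Proposition 5.1.** *Let $\pi:X\to B$ be a Lagrangian fibration of a complex hyperkähler variety. There exist:*

* *a hyperkähler variety $Y$ with a Lagrangian fibration $Y\to B$, of class $f$;*
* *a dominant rational map $Y\dashrightarrow X$ over $B$;*
* *a second rational Lagrangian fibration on $Y$, of class $f'$, such that a positive rational combination of $f$ and $f'$ is ample.*

### Twists

Let $\sigma$ be the class of the symplectic form, and $f$ the pullback of a hyperplane class of $B$. Let $\mathcal A$ be the sheaf, in the analytic topology of $B$, of automorphisms of $X$ over $B$ that are locally exponentials of vertical vector fields. It is a sheaf of abelian groups, acting by translations on the smooth fibres. A class in $H^1(B,\mathcal A)$ defines a *twist* of $X$, obtained by regluing along a Čech cocycle.

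We use the following results.

**(T1)** There is a smooth holomorphic family $(X_t)_{t\in\mathbb C}$ of complex structures on the manifold underlying $X=X_0$. The space $H^{2,0}(X_t)$ is spanned by $\sigma+tf$, and $\pi$ is a holomorphic Lagrangian fibration on each $X_t$ [Ve]. Every $X_t$ is Kähler ([SV]; [Ab, Theorem A(1)]).

**(T2)** There is a homomorphism $\mathbb C\to H^1(B,\mathcal A)$, $t\mapsto\phi_t$, such that $X_t$ is isomorphic over $B$ to the twist by $\phi_t$ ([AR]; in this generality, [Ab, §2.2]).

**(T3)** The manifold $X_t$ is projective if and only if $\phi_t$ is torsion [Ab, Theorem A(2)].

Choose $s:\pi^{-1}(U)\to A$ as in (2.1), with $s(x+a)=s(x)+\nu a$.

**Lemma 5.2.** *Let $N\ge 1$ satisfy $N\equiv1\pmod\nu$ and $N\phi_t=0$. Then there is a dominant rational map $X_t\dashrightarrow X$ over $B$.*

*Proof.* The map
$$\psi(x)=x+\tfrac{N-1}{\nu}\,s(x)$$
satisfies $\psi(x+a)=\psi(x)+Na$. So it is a dominant rational self-map of $X$ over $B$, invariant under translation by $N$-torsion points.

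Multiplication by $N$ is surjective on the sheaf $\mathcal A$. Hence $\phi_t$ is represented by a cocycle $(\phi_{ij})$ with values in $\mathcal A[N]$, on an open cover $(O_i)$ of $B$. We have $\psi\circ\phi_{ij}=\psi$.

The restrictions over the $O_i$ of the closed graph of $\psi$ therefore glue to a closed analytic subset of $X_t\times X$. It is algebraic by (T3) and Chow's theorem. Over $U$ it is the graph of a surjective map. ∎

### Proof of Proposition 5.1

Let $T$ be the orthogonal complement of $\mathrm{NS}(X)$ in $H^2(X,\mathbb Z)$. For $w\in T_{\mathbb Q}$, the Eichler transformation
$$E_w(x)=x+(x,w)f-(x,f)w-\tfrac12(w,w)(x,f)f$$
is an isometry of $H^2(X,\mathbb Q)$. It fixes $f$ and sends $\sigma$ to $\sigma+(\sigma,w)f$. So it is a rational Hodge isometry from $X$ to $X_{(\sigma,w)}$. By (H1), $X_{(\sigma,w)}$ is projective. By (T3), $\phi_{(\sigma,w)}$ is torsion.

Since $T_{\mathbb R}$ contains $\operatorname{Re}\sigma$, there is $u\in T$ of positive square. After replacing $u$ by a multiple, we have
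$$\phi_{(\sigma,u)}=0,\qquad (u,u)=2c\quad\text{with }c\in\mathbb Z_{>0}.$$
Fix an integral ample class $h$ on $X$, and put
$$e=2(f,h)h-(h,h)f,\qquad r=(e,f)>0.$$
Then $(e,e)=0$ and $(e,h)>0$.

For large $N\equiv1\pmod\nu$, set
$$Y=X_{(\sigma,u)/N},\qquad h_N=E_{u/N}(h),\qquad e_N=E_{u/N}(e)=e-\frac rNu-\frac{rc}{N^2}f.$$
Lemma 5.2 gives a dominant rational map $Y\dashrightarrow X$ over $B$.

As $N\to\infty$, the parameter $(\sigma,u)/N$ tends to $0$, and the rational $(1,1)$-class $h_N$ tends to $h$. Being a Kähler class is an open condition in families, so $h_N$ is ample on $Y$ for large $N$. Also
$$2(f,h)\,h_N=e_N+(h,h)f. \tag{5.1}$$

The class $e_N$ is isotropic and pairs positively with $h_N$. By Lemma 3.1 and (5.1), it remains to prove that $(v,e_N)\ge0$ whenever $v$ is the primitive class on the ray of an exceptional prime divisor of $Y$.

Since $f$ is nef on $Y$, we have $(v,f)\ge0$. If $(v,f)=0$, then $(v,e_N)>0$ by (5.1). So suppose that $(v,f)>0$ and $(v,e_N)<0$.

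The class $v$ lies in $E_{u/N}(\mathrm{NS}(X)_{\mathbb Q})$. It is therefore orthogonal to $E_{u/N}(u)=u+\frac{2c}Nf$. Thus
$$\gamma:=-(v,u)=\frac{2c}N(v,f)$$
is a positive integer. Substituting in the formula for $e_N$ gives $(v,e_N)=(v,e)+\frac{r\gamma}{2N}$. Hence
$$\delta:=-2N(v,e_N)=-2N(v,e)-r\gamma$$
is also a positive integer, and
$$\delta+r\gamma\ \text{ is a positive multiple of }2N. \tag{5.2}$$

The plane spanned by $f$ and $e_N$ has signature $(1,1)$, so its orthogonal complement in $\mathrm{NS}(Y)_{\mathbb R}$ is negative definite. Projecting $v$ to this plane and using (3.1), we get
$$-2d\le(v,v)\le\frac{2(v,f)(v,e_N)}r=-\frac{\gamma\delta}{2cr}.$$
So $\gamma\delta\le4crd$, and therefore $\delta+r\gamma\le4crd(r+1)$. The numbers $c$, $r$ and $d$ do not depend on $N$ or $v$. This contradicts (5.2) once $N>2crd(r+1)$. ∎

## 6. Proofs of Theorems A and C

In Theorem A, Lemma 3.1 and specialisation give a rational Lagrangian fibration over a finite extension of $k$. The conclusion is birationally invariant. So in both theorems we may start with a Lagrangian fibration $\pi:X\to B$ over $k$.

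Apply Proposition 5.1 to $X_{\mathbb C}$ and specialise, keeping $X\to B$ fixed. Over a finite extension $k_0$ of $k$ we obtain:

* a hyperkähler variety $Y$ with a Lagrangian fibration $\pi_Y:Y\to B$;
* a dominant rational map $g:Y\dashrightarrow X$ over $B$;
* a second rational Lagrangian fibration on $Y$, such that the span of the two fibration classes contains an ample class.

No prime divisor is orthogonal to both classes. After enlarging $k_0$, Proposition 3.2 gives a non-thin set $G\subset Y(k_0)$ such that the fibres of $\pi_Y$ through points of $G$ have dense rational points. In particular $Y$ has the Hilbert property. This proves Theorem A.

For Theorem C, let $K/k_0$ be finite. The set $G$ remains non-thin in $Y_K$ [Se2, Proposition 3.2.1]. We now use the generic point argument of [CT].

Let $s:\pi^{-1}(U)\to A$ be as in (2.1). The map $s\circ g$ defines a point of $A(K(Y))$. It dominates $A$, so no nonzero multiple of it lies in $A(K(B))$. Both groups are finitely generated, and hence
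$$\operatorname{rank}A(K(Y))>\operatorname{rank}A(K(B)).$$
By Néron's specialisation theorem ([Se1, §11.1]; see also [CT]), the map $A(K(Y))\to A_{\pi_Y(y)}(K)$ is injective for all $y\in Y(K)$ outside a thin set.

Let $U'\subset U$ be a dense open over which $g$ restricts to dominant rational maps $Y_b\dashrightarrow X_b$. Remove from $G$ the thin set above and the points not lying over $U'$. The remaining set $G'$ is not thin. For every $b\in\pi_Y(G')$, the set $X_b(K)$ is Zariski dense in $X_b$, and
$$\operatorname{rank}A_b(K)>\operatorname{rank}A(K(B)).$$

Finally, the generic fibre of $\pi_Y$ is geometrically integral. So every finite extension of $K(B)$ is linearly disjoint from $K(Y)$, and the inverse image under $\pi_Y$ of a thin set is thin. Therefore $\pi_Y(G')$ is not thin. This proves Theorem C. ∎

## References

[Ab] A. Abasheva, *Shafarevich–Tate groups of holomorphic Lagrangian fibrations II*, arXiv:2407.09178.

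[AR] A. Abasheva, V. Rogov, *Shafarevich–Tate groups of holomorphic Lagrangian fibrations*, arXiv:2112.10921.

[AV] E. Amerik, C. Voisin, *Potential density of rational points on the variety of lines of a cubic fourfold*, Duke Math. J. 145 (2008).

[BT] F. Bogomolov, Yu. Tschinkel, *Density of rational points on elliptic K3 surfaces*, Asian J. Math. 4 (2000).

[CDJLZ] P. Corvaja, J. L. Demeio, A. Javanpeykar, D. Lombardo, U. Zannier, *On the distribution of rational points on ramified covers of abelian varieties*, Compos. Math. 158 (2022).

[CT] J.-L. Colliot-Thélène, *Point générique et saut du rang du groupe de Mordell–Weil*, Acta Arith. 196 (2020).

[CZ] P. Corvaja, U. Zannier, *On the Hilbert property and the fundamental group of algebraic varieties*, Math. Z. 286 (2017).

[De] J. L. Demeio, *Elliptic fibrations and the Hilbert property*, arXiv:1808.09808.

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

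[GH] D. Gvirtz-Chen, Z. Huang, *Rational curves and the Hilbert property on Jacobian Kummer varieties*, arXiv:2205.04364.

[GM] D. Gvirtz-Chen, G. Mezzedimi, *Non-thin rational points for elliptic K3 surfaces*, 2024.

[Go] T. Gong, *On potential density of rational points on hyperkähler varieties*, arXiv:2611.00311.

[GS] A. Garbagnati, C. Salgado, *Rank jumps and multisections of elliptic fibrations on K3 surfaces*, arXiv:2505.15159.

[HM] D. Huybrechts, M. Mauri, *Lagrangian fibrations*, Milan J. Math. 90 (2022).

[HT] B. Hassett, Yu. Tschinkel, *Abelian fibrations and rational points on symmetric products*, Internat. J. Math. 11 (2000).

[Hu] D. Huybrechts, *Compact hyperkähler manifolds*, in *Calabi–Yau manifolds and related geometries*, Springer, 2003.

[LS] D. Loughran, C. Salgado, *Rank jumps on elliptic surfaces and the Hilbert property*, arXiv:1907.01987.

[Ma1] E. Markman, *Prime exceptional divisors on holomorphic symplectic varieties and monodromy reflections*, Kyoto J. Math. 53 (2013).

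[Ma2] E. Markman, *A survey of Torelli and monodromy results for holomorphic-symplectic varieties*, in *Complex and differential geometry*, Springer, 2011.

[MZ] D. Matsushita, D.-Q. Zhang, *Zariski F-decomposition and Lagrangian fibration on hyperkähler manifolds*, arXiv:0907.5311.

[Ni] V. V. Nikulin, *On arithmetic groups generated by reflections in Lobachevskii spaces*, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).

[OA] OpenAI, *The strong hyperkähler SYZ conjecture*, preprint, 2026, github.com/openai/math.

[PS] H. Pasten, C. Salgado, *Non-thin rank jumps for double elliptic K3 surfaces*, Manuscripta Math. (2024).

[Se1] J.-P. Serre, *Lectures on the Mordell–Weil theorem*, 3rd ed., Vieweg, 1997.

[Se2] J.-P. Serre, *Topics in Galois theory*, 2nd ed., A K Peters, 2008.

[SV] A. Soldatenkov, M. Verbitsky, *Hermitian-symplectic and Kähler structures on degenerate twistor deformations*, arXiv:2407.07867.

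[Ve] M. Verbitsky, *Degenerate twistor spaces for hyperkähler manifolds*, J. Geom. Phys. 91 (2015).
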